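\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}

\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\T{\mathbb T}
\def\OO{\mathcal O}
\def\N{\mathrm N}
\def\fp{\mathfrak p}
\def\fq{\mathfrak q}
\def\fd{\mathfrak d}
\def\ff{\mathfrak f}
\def\x{\mathbf x}
\def\y{\mathbf y}
\def\pmod #1{\ ({\rm mod}\ #1)}
\def\le{\leqslant}
\def\ge{\geqslant}

\begin{document}

\title{Four squares of primes in number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the local-global principle for sums of four squares of prime elements in every number field, the represented integer being of large norm if the field is totally real. When the field has at least six complex places, we also obtain the Hardy--Littlewood asymptotic formula for the representations of each admissible integer, counted by height.
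\end{abstract}

\maketitle

\section{Introduction}

Hua \cite{H} showed in 1938 that five squares of primes suffice to represent all large integers in the class $5$ modulo $24$. The corresponding conjecture for four squares was long approached only through weaker statements, involving almost primes \cite{BF} or exceptional sets \cite{KZ}. A proof was given very recently by Green and Peluse \cite{GP}, and a related argument was found by Ding, Li, Liu, Sun and Zhao \cite{DLLSZ}. The solutions constructed in \cite{GP} are of a special kind. As is pointed out there, the method gives neither an asymptotic formula nor a lower bound of the expected order.

Let $K$ be a number field of degree $n$ with ring of integers $\OO$. Siegel \cite{S} proved in 1921 that every totally positive element of $K$ is a sum of four squares in $K$. Additive problems in prime elements, that is, in generators of nonzero prime ideals of $\OO$, were taken up by Mitsui \cite{M2} for Goldbach's problem and by Rieger \cite{R1} for the Waring--Goldbach problem with many summands. More recently, Kai \cite{Kai} extended to $K$ the theorem of Green, Tao and Ziegler on linear equations in primes. We are not aware of any field other than $\Q$ for which the solubility of
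\begin{equation}\label{eq}
\nu=\pi_1^2+\pi_2^2+\pi_3^2+\pi_4^2
\end{equation}
in prime elements has been settled.

Call a nonzero $\nu\in\OO$ \emph{admissible} if it is positive at every real place and $\nu\equiv a_1^2+\cdots+a_4^2\pmod{24}$ for some $a_j\in\OO$ coprime to $6$. These conditions are necessary for \eqref{eq} to have a solution in primes not dividing $6$. Our first result shows that they suffice.

\begin{thm}\label{thm1}
Let $K$ be a number field and let $\nu\in\OO$ be admissible.

{\rm(i)} If $K$ is totally real and the norm of $\nu$ is sufficiently large in terms of $K$, then \eqref{eq} has a solution in prime elements not dividing $6$.

{\rm(ii)} If $K$ is not totally real, then \eqref{eq} has infinitely many such solutions.
\end{thm}

For example, every nonzero Gaussian integer $2a+4bi$ is a sum of four squares of Gaussian primes in infinitely many ways.

In fields with enough complex places we can count all the solutions. Put
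$$F(\x)=x_1^2+\cdots+x_4^2,\qquad
H(\x)=\prod_{\sigma:K\to\mathbb C}\Big(\sum_{j=1}^4|\sigma x_j|^2\Big)^{1/2}.$$
Both functions extend to $K_\infty^4$, where $K_\infty=K\otimes\R$. We normalize Haar measure on $K_\infty$ so that $\OO$ has covolume $1$. Let $\mu_\infty=d\y/dF$ be the Leray measure on the quadric $F(\y)=\nu$ in $K_\infty^4$, and let $\mathfrak I(B)=\mu_\infty\{\y:H(\y)\le B\}$. For a prime ideal $\fp$ of norm $P$, define
$$\sigma_\fp=\Big(1-\frac1P\Big)^{-4}\lim_{j\to\infty}P^{-3j}
\#\{\x\in((\OO/\fp^j)^\times)^4:F(\x)\equiv\nu\},$$
and set $\mathfrak S(\nu)=\prod_\fp\sigma_\fp$. Let $\kappa$ be the residue of $\zeta_K$ at $1$.

\begin{thm}\label{thm2}
Suppose that $K$ has $r_2\ge6$ complex places, and let $\nu\in\OO$ be admissible. Then, as $B\to\infty$,
$$\sum_{\substack{\pi_1^2+\cdots+\pi_4^2=\nu\\ H(\pi_1,\ldots,\pi_4)\le B}}\ \prod_{j=1}^4\log\N\pi_j
\ \sim\ \kappa^{-4}\,\mathfrak S(\nu)\,\mathfrak I(B).$$
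Here $\mathfrak S(\nu)>0$, and $\mathfrak I(B)\sim c(K,\nu)B^2(\log B)^{r_2-1}$ with $c(K,\nu)>0$.
\end{thm}

This applies, for instance, to all cyclotomic fields of degree at least $12$. We do not obtain an asymptotic formula when $r_2\le5$, and in particular not over $\Q$.

Theorem \ref{thm1} is proved by the averaging device of \cite{GP}, in which $\pi_1^2+\pi_2^2$ and $\pi_3^2+\pi_4^2$ are made divisible by integers with many prime factors. Over $K$ this requires a uniform version of Kloosterman's theorem on four squares, and a possible exceptional zero has to be taken into account. Both matters are dealt with in Section 3.

For Theorem \ref{thm2} no divisibility may be imposed on the solutions. We multiply each solution by a unit $u$ to bring it into a box of side $X$. This turns \eqref{eq} into about $(\log X)^{r_2-1}$ equations with left hand sides $\nu u^2$, and the circle method leads to an integral $\int|T(\alpha)|^4|G(\alpha)|\,d\alpha$, where $T$ is a sum over squares of primes and $G$ is a lacunary sum over units. We divide the range of integration according to the size of $G$, as is done for powers of $2$ by Gallagher \cite{G} and, in the presence of four squares of primes, in \cite{LLZ,Z}. The difficulty is that only one factor $G$ is available. We need almost square root cancellation in it, and the set on which this fails is too large for a pointwise bound on $T$ to be useful. Lemma \ref{small} overcomes this. It shows that, after the primes are compared with a sieve model, the fourth moment of the error is negligible on \emph{every} set of measure at most $\exp(-(\log\log X)^4)$. In its proof the divisibility condition is introduced through an inequality, so that no solutions are lost.

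\section{Preliminary results}

For $x\in K_\infty=\prod_vK_v$ we write $|x|=\max_v|x_v|$, where $|x_v|$ is the usual modulus, and $\N x=\prod_v|x_v|^{[K_v:\R]}$. For vectors, $|\cdot|$ is the maximum over the coordinates. Let $e(x)=\exp(2\pi i\,\mathrm{Tr}\,x)$, let $\mathfrak D$ be the different, and give $\T=K_\infty/\mathfrak D^{-1}$ total measure $1$. The letter $P$ always stands for $\N\fp$. We use $\tau$ and $\omega$ for the numbers of ideal divisors and of prime ideal divisors.

Throughout, $X$ is large and
$$L=\log X,\qquad k=[(\log L)^2],\qquad Q=\exp(L^{1/10}).$$
The positive constants $c$ and $C$ depend only on $K$ and may change from line to line. The constant $A$ is arbitrarily large and $\varepsilon>0$ is arbitrarily small. Implied constants may depend on $K$, $A$, $\varepsilon$ and on fixed smooth functions.

We use the following standard facts freely. A fractional ideal $\mathfrak a$ has a $\Z$-basis of size $O(\N\mathfrak a^{1/n})$, and its nonzero elements satisfy $|x|\ge\N\mathfrak a^{1/n}$. By Dirichlet's unit theorem, for each $t\in K_\infty^\times$ there is a unit $u$ with $|u_vt_v|\asymp(\N t)^{1/n}$ for all $v$. Also, a nonzero integral ideal has $O(L^n)$ generators with $|x|\ll X$.

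Let $\Lambda(x)=\log\N x$ if $x$ is a prime element, and $\Lambda(x)=0$ otherwise. With $\Pi=\prod_{p<Q}p$, put
$$\Lambda_0(x)=\kappa^{-1}\prod_{\fp\mid\Pi}\Big(1-\frac1P\Big)^{-1}1_{(x,\Pi)=1}.$$
There is at most one primitive quadratic Hecke character $\psi$, of conductor $\ff$ with $\N\ff<Q$, whose $L$-function has a real zero $\beta>1-c/\log Q$. The Siegel model is
$$\Lambda^\sharp(x)=\Lambda_0(x)\big(1-\psi(x\OO)(\N x)^{\beta-1}\big).$$
If there is no such character, then $\Lambda^\sharp=\Lambda_0$ and $\ff=\OO$. We have $0\le\Lambda^\sharp\ll L^{1/10}$. Only finitely many quadratic characters have conductor below a given bound. Hence $\N\ff\to\infty$ as $X\to\infty$ through values for which $\psi$ exists.

Let $\mathcal F$ be the set of functions $f:\OO\to\mathbb C$ that vanish for $|x|>X$ and satisfy $|f|\le\Lambda+\Lambda^\sharp$. Such functions are $O(L)$. Their Gowers $U^3$ norm is given by
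$$\|f\|^8=X^{-4n}\sum_{x\in\OO}\ \sum_{\mathbf h\in\OO^3}\ \prod_{\mathbf j\in\{0,1\}^3}
\mathcal C^{j_1+j_2+j_3}f(x+\mathbf j\cdot\mathbf h),$$
where $\mathcal C$ is complex conjugation. This norm is unchanged when $f(x)$ is multiplied by $e(\xi x)$.

\begin{lemma}[Kai \cite{Kai}]\label{kai}
There is $c_0=c_0(K)>0$ such that, for large $X$,
$$\big\|(\Lambda-\Lambda^\sharp)1_{|x|\le X}\big\|\le\exp(-L^{c_0}).$$
\end{lemma}

This is the comparison with the Siegel model in \cite{Kai}. It results from Kai's bound for correlations of $\Lambda-\Lambda^\sharp$ with nilsequences and the inverse theorem of \cite{LSS}; see the outline in \cite[\S2]{Kai}. Kai includes prime powers in $\Lambda$. There are only $O(X^{n/2}L^n)$ proper prime powers with $|x|\le X$, so they change the norm by $O(X^{-c})$.

We call $f\in\mathcal F$ \emph{uniform} if $\|f\|\le\exp(-L^{c_0})$. By a \emph{weight} we mean a smooth function $W$ with compact support in the open set
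$$\{\y\in K_\infty^4:\ |\y|<1,\ \y_v\ne\mathbf 0\text{ for all }v\}.$$
On this set $F$ is a submersion. Hence the image of the measure $W(\y)\,d\y$ under $F$ has a smooth, compactly supported density, which we denote by $\rho_W$. We write $\widehat W(\eta)=\int W(\y)e(-\eta\cdot\y)\,d\y$.

\begin{lemma}\label{split}
Let $W$ be a weight. Then
$$W(\x/X)\Big(\prod_{j=1}^4\Lambda(x_j)-\prod_{j=1}^4\Lambda^\sharp(x_j)\Big)$$
is an integral, against a complex measure of total variation $O(1)$, of products $f_1(x_1)\cdots f_4(x_4)$ in which all $f_j$ lie in $\mathcal F$ and one of them is uniform.
\end{lemma}

\begin{proof}
Restrict each variable to $|x_j|\le X$, replace the factors $\Lambda$ by $\Lambda^\sharp$ one at a time, and insert $W(\x/X)=\int\widehat W(\eta)e(\eta\cdot\x/X)\,d\eta$. Then apply Lemma \ref{kai}.
\end{proof}

For $\nu\ne0$, define a measure $\mu_\fp$ on $\OO_\fp^4$ by
$$\int\phi\,d\mu_\fp=\lim_{j\to\infty}P^j\int_{F(\x)\equiv\nu\pmod{\fp^j}}\phi(\x)\,d\x$$
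for locally constant $\phi$, where $\OO_\fp^4$ has volume $1$. Then $\sigma_\fp$ is the measure of $(\OO_\fp^\times)^4$ multiplied by $(1-1/P)^{-4}$. Put $\sigma_\fp'=\mu_\fp(\OO_\fp^4)$.

\begin{lemma}\label{local}
The following estimates hold uniformly for admissible $\nu$.

{\rm(i)} Both $\sigma_\fp$ and $\sigma'_\fp$ are $\gg1$ and equal to $1+O(P^{-1})$. If $\fp\nmid\nu$, both are $1+O(P^{-3/2})$.

{\rm(ii)} If $\fp\nmid2$ and $\emptyset\ne I\subseteq\{1,2,3,4\}$, then
$$\int_{(\OO_\fp^\times)^4}\prod_{j\in I}\Big(\frac{x_j}{\fp}\Big)d\mu_\fp\ll P^{-1}.$$
\end{lemma}

\begin{proof}
A unit has $O(1)$ square roots modulo $\fp^j$, so the primitive vectors have $\mu_\fp$-measure $O(1)$. By scaling, the vectors divisible exactly by $\fp^i$ have measure $O(P^{-2i})$. For odd $\fp$, Hensel's lemma shows that each nonzero solution modulo $\fp$ carries measure $P^{-3}$. By the evaluation of Gauss sums, the congruence $x_1^2+\cdots+x_s^2\equiv\nu\pmod\fp$ has $P^{s-1}+O(P^{s/2})$ solutions, and the error is $O(P^{(s-1)/2})$ if $\fp\nmid\nu$. Inclusion-exclusion now gives the asymptotic estimates in (i).

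For the lower bound we need only consider bounded $P$. If $\fp$ is odd, it is enough to find one solution in units modulo $\fp$. For $\fp\mid3$ admissibility provides one. For $P=5$ the sums of four terms $\pm1$ cover all residues. For $P\ge7$, a nonzero residue has at least $P-1$ representations as $x^2+y^2$, at most four of which have $xy=0$, and $\nu$ is a sum of two nonzero residues. Now let $\fp\mid2$, and take $a_j$ as in the definition of admissibility. If $x_j\equiv a_j\pmod8$ for $j\le3$, then $\nu-x_1^2-x_2^2-x_3^2$ lies in $a_4^2(1+8\OO_\fp)$ and is the square of a unit. So $\sigma_\fp\gg1$ in all cases, and hence $\sigma'_\fp\gg1$.

The integral in (ii) equals $P^{-4}\sum_\theta\theta(-\nu)g_1(\theta)\cdots g_4(\theta)$. Here $\theta$ runs over the additive characters modulo $\fp$, and $g_j(\theta)$ is the sum of $\theta(x^2)$ over $x\ne0$, twisted by the Legendre symbol when $j\in I$. The trivial character contributes nothing. For the other characters, $g_j(\theta)$ is a sum of at most two Gauss sums, so $|g_j(\theta)|\le2\sqrt P$.
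\end{proof}

In particular, $\mathfrak S(\nu)$ converges to a positive number, and $\mu=\prod_\fp\mu_\fp$ is a finite measure. If $|\nu|\ll X^2$, then $\sum_{\fp\mid\nu}P^{-1}\ll\log\log L$, so every subproduct of $\mathfrak S(\nu)$ is $\gg L^{-1}$.

\begin{lemma}\label{divisor}
Let $\delta=\pm1$, and let $r(m)$ count the pairs $(s,t)\in\OO^2$ with $|s|,|t|\le X$ and $s^2+\delta t^2=m$. Let $M\le X^{1/2}$ be a positive integer, let $m_0\in\OO$ be coprime to $M$, and let $X\le Y\le X^2$. Then
$$\sum_{\substack{0<|m|\le Y\\ m\equiv m_0\pmod M}}r(m)^3\ll L^C(Y/M)^n.$$
\end{lemma}

\begin{proof}
The integer $s+t\sqrt{-\delta}$ of $K(\sqrt{-\delta})$ divides $m$, and together with $m\neq0$ it determines $(s,t)$. Counting ideal divisors and then their generators, we get $r(m)\ll\tau(m)^2L^{2n}$.

We now use van der Corput's device for shortening divisor sums. At most four prime factors of $m$ have norm exceeding $Y^{n/4}$. The others can be collected greedily into at most four ideals, each of norm at most $Y^{n/2}$. Hence $\tau(m)\le16\tau(\fd)^4$ for some $\fd\mid m$ with $\N\fd\le Y^{n/2}$. Such an ideal is coprime to $M$, and it divides $O((Y/M)^n/\N\fd)$ of the numbers $m$ in the sum. The lemma follows from $\sum_{\N\fd\le Y^{n/2}}\tau(\fd)^{24}/\N\fd\ll L^C$.
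\end{proof}

\section{An application of Kloosterman's method}

In this section we count representations weighted by $\Lambda^\sharp$. We use the delta symbol of \cite{DFI,HB}. Versions of it over number fields are given in \cite{BV,Getz}; a simple one, with a sum over elements, is enough here.

\begin{lemma}\label{kloos}
Let $W$ be a weight and let $\nu$ be admissible with $|\nu|\le4X^2$. Let $M\le X$ be a positive integer, and let $\phi$ be a function on $(\OO/M)^4$ with $|\phi|\le1$. Then
$$\sum_{F(\x)=\nu}\phi(\x)W(\x/X)=X^{2n}\rho_W(\nu/X^2)\int\phi\,d\mu+O(M^CX^{2n-1/5}).$$
The estimate is uniform over weights with bounded derivatives and support in a fixed compact set.
\end{lemma}

\begin{proof}
For an ideal $\fq$ and $\xi\in K^4$, put
$$S_\fq(\xi)=\sum_\gamma\mathbb E_\x\,\phi(\x)\,e\big(\gamma(F(\x)-\nu)+\xi\cdot\x\big).$$
Here $\gamma$ runs over the elements of $K/\mathfrak D^{-1}$ with annihilator $\fq$, and $\mathbb E_\x$ is the mean value of a periodic function on $\OO^4$. The sum vanishes unless every $\xi_j$ lies in $(M\fq\mathfrak D)^{-1}$.

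Write $\fq=\fq_1\fq_2$, where $\fq_2$ is the largest divisor of $\fq$ coprime to $2M\nu$. By the Chinese remainder theorem, $S_\fq(\xi)$ splits into two factors. In the first we fix $\x$ modulo $M$. Squaring and differencing shows that each of the four one-dimensional means is $O(M^n\N\fq_1^{-1/2})$, so this factor is $O(M^{4n}/\N\fq_1)$. In the second we complete the square. The fourth power of a quadratic Gauss sum modulo $\fq_2$ is $\N\fq_2^2$. So the second factor is $\N\fq_2^{-2}$ times a Kloosterman sum with one argument coprime to $\fq_2$. Weil's bound (see \cite{BM} for number fields) gives
$$S_\fq(\xi)\ll M^{4n}\Delta(\fq),\qquad
\Delta(\fq)=\N\fq_1^{-1}\,\N\fq_2^{-4/3}.$$
An Euler product shows that
\begin{equation}\label{Delta}
\sum_\fq\Delta(\fq)\N\fq^{1/4}\ll\prod_{\fp\mid2M\nu}(1-P^{-3/4})^{-1}\ll X^\varepsilon.
\end{equation}
By orthogonality, the sum of $S_\fq(0)$ over $\fq\mid\mathfrak b$ is $\N\mathfrak b\,\mathbb E_\x\phi(\x)1_{\mathfrak b\mid F(\x)-\nu}$. Therefore
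\begin{equation}\label{series}
\sum_\fq S_\fq(0)=\int\phi\,d\mu.
\end{equation}

Fix $\Phi\in C_c^\infty(K_\infty^\times)$ with $\int\Phi=1$. Then $\Omega=\sum_{b\in\OO}\Phi(b/X)$ equals $X^n+O(X^{-A})$. Pairing $b$ with $m/b$, we have for $m\in\OO$
$$\Omega\,1_{m=0}=\sum_{\substack{b\in\OO\setminus\{0\}\\ b\mid m}}
\Big(\Phi\Big(\frac bX\Big)-\Phi\Big(\frac m{bX}\Big)\Big).$$
Put $t_0=\nu/X^2$, and for $t\in K_\infty^\times$ and $\eta\in K_\infty^4$ define
$$h(t,\eta)=\frac1{\N t}\int W(\y)\Big(\Phi(t)-\Phi\Big(\frac{F(\y)-t_0}t\Big)\Big)e(-\eta\cdot\y)\,d\y.$$
This vanishes unless $|t|\ll1$. We take $m=F(\x)-\nu$, detect the condition $b\mid m$ by additive characters, and apply Poisson summation in $\x$. The sum in the lemma becomes
\begin{equation}\label{poisson}
\frac{X^{3n}}\Omega\sum_\fq\sum_{\xi\in K^4}S_\fq(\xi)\sum_{0\ne b\in\fq}h(b/X,X\xi).
\end{equation}

Let $\rho_\eta$ be the density attached to the weight $W(\y)e(-\eta\cdot\y)$. Then
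\begin{equation}\label{hform}
h(t,\eta)=\frac{\Phi(t)}{\N t}\widehat W(\eta)-\int\Phi(s)\rho_\eta(t_0+ts)\,ds.
\end{equation}
The form $F$ does not vanish identically on any hyperplane of $K_v^4$. Hence a nonzero real linear function, restricted to a level set of $F$ in the support of $W$, has a nonzero derivative of order one or two at every point. By \cite[Chapter VIII, Theorem 2]{Stein} and compactness, $\rho_\eta\ll(1+|\eta|)^{-1/2}$ uniformly, and the same bound follows for $h$. On the other hand, the integrand defining $h$ is supported on a set of measure $O(\N t)$, and each differentiation of its amplitude at the place $v$ costs $O(|t_v|^{-1})$. Partial integration gives $h\ll(1+|t\eta|)^{-A}$. Taking a geometric mean, we obtain
\begin{equation}\label{hbound}
h(t,\eta)\ll(1+|\eta|)^{-1/4}(1+|t\eta|)^{-A}.
\end{equation}

Consider the terms of \eqref{poisson} with $\xi\ne0$ and a given $\fq$. We have $|\xi|\gg M^{-1}\N\fq^{-1/n}$, and $\zeta=b\xi$ is a nonzero vector with coordinates in $(M\mathfrak D)^{-1}$. If $\zeta_j\ne0$, then the integral ideal $b\fq^{-1}$ divides $\zeta_jM\mathfrak D$. Since $|b|\ll X$, each $\zeta$ arises from $O((M|\zeta|L)^n)$ pairs $(b,\xi)$. By \eqref{hbound} and \eqref{Delta}, the terms with $\xi\ne0$ contribute
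$$\ll M^CL^nX^{2n}\sum_\fq\Delta(\fq)\big(\N\fq^{1/n}/X\big)^{1/4}\ll M^CX^{2n-1/5}.$$

It remains to treat $\xi=0$. By \eqref{hform}, $h(t,0)$ extends to a smooth function of compact support on $K_\infty$. Its value at $t=0$ is $-\rho_W(t_0)$. Its integral is zero, because both terms in \eqref{hform} have integral $\widehat W(0)\int\Phi(s)\,ds/\N s$. Consequently
$$\sum_{0\ne b\in\fq}h(b/X,0)=\rho_W(t_0)+O\big((\N\fq/X^n)^{1/4}\big).$$
For $\N\fq\le X^n$ this follows by Poisson summation over $\fq$, and for larger $\fq$ the sum has $O(1)$ nonzero terms. An appeal to \eqref{Delta} and \eqref{series} finishes the proof.
\end{proof}

\begin{lemma}\label{model}
Let $W$ be a fixed weight and let $\nu$ be admissible with $|\nu|\le4X^2$. Let $M<Q$ be a squarefree positive integer coprime to $2\mathfrak D\ff$. Suppose that $\mathbf a\in((\OO/M)^\times)^4$ satisfies $F(\mathbf a)\equiv\nu\pmod M$. Then, uniformly in $\nu$, $M$ and $\mathbf a$,
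$$\sum_{\substack{F(\x)=\nu\\ \x\equiv\mathbf a\pmod M}}W(\x/X)\prod_{j=1}^4\Lambda^\sharp(x_j)
=\kappa^{-4}\mathfrak S_MX^{2n}\big(\rho_W(\nu/X^2)+o(1)\big),$$
where
$$\mathfrak S_M=\prod_{\fp\mid M}\frac P{(P-1)^4}\prod_{\fp\nmid M}\sigma_\fp.$$
\end{lemma}

\begin{proof}
Expanding the product, we write the sum as $\sum_I(-1)^{|I|}Z_I(W)$. Here $I\subseteq\{1,2,3,4\}$ is the set of $j$ for which the factor $\psi(x_j\OO)(\N x_j)^{\beta-1}$ is chosen. If $\psi$ does not exist, only $I=\emptyset$ occurs. For $I\ne\emptyset$, suppose first that $W$ is supported in $(K_\infty^\times)^4$.

We have $\psi(x\OO)=\psi_0(x)\psi_\infty(x)$, where $\psi_0$ is a primitive real character modulo $\ff$ and $\psi_\infty$ is a product of signs. Put
\begin{align*}
W_I(\y)&=W(\y)\prod_{j\in I}\psi_\infty(y_j)(X^n\N y_j)^{\beta-1},\\
\phi_I(\x)&=1_{\x\equiv\mathbf a\pmod M}\,1_{(x_1x_2x_3x_4,\ff)=1}\prod_{j\in I}\psi_0(x_j).
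\end{align*}
The derivatives of $W_I$ are bounded independently of $X$. We must sift $z=x_1x_2x_3x_4$ by the product $\mathfrak P$ of those $\fp\mid\Pi$ that do not divide $M\ff$. Brun's inequality gives
\begin{equation}\label{brun}
\Big|1_{(z,\mathfrak P)=1}-\sum_{\substack{\fd\mid(z,\mathfrak P)\\ \omega(\fd)<k}}(-1)^{\omega(\fd)}\Big|
\le\sum_{\substack{\fd\mid(z,\mathfrak P)\\ \omega(\fd)=k}}1.
\end{equation}
For each $\fd$ on the left we apply Lemma \ref{kloos} to $W_I$ and $\phi_I1_{\fd\mid z}$. For each $\fd$ on the right we apply it to a fixed weight majorizing $|W_I|$ and to $\phi_\emptyset1_{\fd\mid z}$. The moduli and the number of terms are at most $Q^{O(k)}=X^{o(1)}$. So the errors add up to $O(X^{2n-1/6})$, which is negligible since $\mathfrak S_M\ge X^{-o(1)}$.

Let $\lambda$ be the multiplicative function with $\lambda(\fp)=1-\mu_\fp((\OO_\fp^\times)^4)/\sigma'_\fp$. Then $\int\phi_I1_{\fd\mid z}\,d\mu=\lambda(\fd)\int\phi_I\,d\mu$. Lemma \ref{local} gives $\lambda(\fp)\ll1/P$ and $1-\lambda(\fp)\gg1$, so
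$$\sum_{\fd\mid\mathfrak P,\ \omega(\fd)\ge k}\lambda(\fd)\le2^{-k}\prod_{\fp\mid\mathfrak P}(1+2\lambda(\fp))
=o\Big(\prod_{\fp\mid\mathfrak P}(1-\lambda(\fp))\Big).$$
Since $\nu$ has $O(L)$ prime factors, the same lemma shows that the products of $\sigma_\fp$ and of $\sigma'_\fp$ over $\fp\nmid\Pi$ are both $1+o(1)$. For $\fp\mid M$, the class of $\mathbf a$ has $\mu_\fp$-measure $P^{-3}$. Collecting these facts, we find that
\begin{equation}\label{ZI}
Z_I(W)=\kappa^{-4}\mathfrak S_MX^{2n}\big(\theta_I\,\rho_{W_I}(\nu/X^2)+o(1)\big),
\end{equation}
where $\theta_I=\int\phi_I\,d\mu\big/\int\phi_\emptyset\,d\mu$. The case $I=\emptyset$ gives the main term.

Let $I\ne\emptyset$. The odd part of $\ff$ is squarefree, the remaining part divides $8$, and at each odd $\fp\mid\ff$ the component of $\psi_0$ is the Legendre symbol. As $\N\ff\to\infty$, Lemma \ref{local} yields
$$|\theta_I|\le\prod_{\fp\mid\ff,\ \fp\nmid2}\min(1,C/P)=o(1).$$

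Finally we remove the restriction on the support. The hyperplanes $y_{j,v}=0$ meet every level set of $F$ in a null set. Thus, by Dini's theorem, for any $\varepsilon>0$ we can write $W=W'+W''$, where $W'$ is a weight supported in $(K_\infty^\times)^4$ and $|W''|\le W^+$ for a weight $W^+$ with $\sup\rho_{W^+}\le\varepsilon$. We have $|Z_I(W'')|\le Z_\emptyset(W^+)$, and \eqref{ZI} holds for all weights when $I=\emptyset$. Hence $Z_I(W)=o(\mathfrak S_MX^{2n})$ for every $I\ne\emptyset$.
\end{proof}

\section{Mean value estimates}

We begin with a standard inequality of generalized von Neumann type, keeping track of the coefficients as in \cite[\S2]{GP}.

\begin{lemma}\label{neumann}
Let $\ell_1,\ldots,\ell_4$ be pairwise non-proportional binary linear forms with rational integer coefficients of size at most $J$. Let $\phi$ be a function on $(\OO/M)^2$ with $|\phi|\le1$, where $M$ is a positive integer. Then for $f_1,\ldots,f_4\in\mathcal F$ we have
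$$\sum_{\mathbf w\in\OO^2}\phi(\mathbf w)\prod_{j=1}^4f_j(\ell_j(\mathbf w))\ll(JM)^CX^{2n}L^3\min_j\|f_j\|.$$
\end{lemma}

\begin{proof}
Every additive character of $\OO^2$ has the form $e(\xi_1\ell_1(\mathbf w)+\xi_2\ell_2(\mathbf w))$ and can be absorbed into $f_1$ and $f_2$. So, at the cost of a factor $M^{2n}$, we may take $\phi=1$.

The summand vanishes unless $|\mathbf w|\le2JX$. Insert a factor $V(\mathbf w/JX)$, where $V$ is smooth, equals $1$ for $|\y|\le2$, and vanishes for $|\y|\ge3$. Choose a rational prime $p$ with $10J^2X<p\le20J^2X$. The sum is unchanged if the cutoff and the $f_j$ are made periodic modulo $p$ and $\mathbf w$ runs over $(\OO/p)^2$. By Poisson summation, the absolute values of the Fourier coefficients of the periodic cutoff have sum $O(1)$. We may therefore remove it by absorbing characters once more.

The determinants of the pairs $\ell_i,\ell_j$ are invertible modulo $p$. Three applications of Cauchy's inequality bound the resulting sum by $O(p^{2n}L^3)$ times the $U^3(\OO/p)$ norm of any one $f_j$. Since $p>4X$, that norm equals $(X/p)^{n/2}\|f_j\|$.
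\end{proof}

Call $D$ \emph{special} if it is a product of $k$ distinct rational primes $p\equiv1\pmod4$ in $[L^2,2L^2]$. Then $D\le\exp(3(\log L)^3)$, and $D$ is coprime to $2\mathfrak D$. Given $\delta=\pm1$, there are $2^k$ classes $\iota\in\Z/D$ with $\iota^2\equiv-\delta$. For $f_1,f_2\in\mathcal F$ and $m\in\OO$, define
\begin{equation}\label{defR}
R(m)=2^{-k}\sum_\iota\ \sum_{\substack{x^2+\delta y^2=Dm\\ x\equiv\iota y\pmod D}}f_1(x)f_2(y).
\end{equation}
For $K=\Q$ and $\delta=1$, the next lemma is essentially the argument of \cite[Proposition 1.2]{GP}.

\begin{lemma}\label{variance}
Let $D$ be special, let $M$ be $1$ or special, and let $m_0\in\OO$ be coprime to $M$. Then
$$\sum_{\substack{m\ne0\\ m\equiv m_0\pmod M}}|R(m)|^2\ll\frac{X^{2n}L^C}{(DM)^n}.$$
If $f_1$ or $f_2$ is uniform, then $L^C$ may be replaced by $L^{-A}$.
\end{lemma}

\begin{proof}
For each $\iota$ there are $a,b\in\Z$ with $a^2+\delta b^2=D$ and $a\equiv\iota b\pmod D$. If $\delta=1$, let $a+bi$ generate the ideal $(D,\iota+i)$ of $\Z[i]$. If $\delta=-1$, take $a-b=(D,\iota-1)$ and $a+b=(D,\iota+1)$. In both cases $|a|+|b|\le D$, and $(b,D)=1$ because $D$ is squarefree. The matrix
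$$\Theta_\iota=\begin{pmatrix}a&-\delta b\\ b&a\end{pmatrix}$$
has determinant $D$, and its columns satisfy $x\equiv\iota y\pmod D$. It therefore maps $\Z^2$ onto the lattice defined by this congruence, and likewise over $\OO$. With $g(s,t)=s^2+\delta t^2$, we have $g(\Theta_\iota\mathbf w)=Dg(\mathbf w)$. Hence
$$R(m)=\sum_{g(\mathbf w)=m}S(\mathbf w),\qquad
S(\mathbf w)=2^{-k}\sum_\iota(f_1\otimes f_2)(\Theta_\iota\mathbf w).$$

The function $S$ is $O(L^2)$, and it vanishes unless $|\mathbf w|\le X$ and $|g(\mathbf w)|\le2X^2/D$. Let $\mathcal B$ be the set of such $\mathbf w$ with $g(\mathbf w)\equiv m_0\pmod M$, and put $Z=X^{2n}(DM)^{-n}$. By Lemma \ref{divisor} and the bound $r(0)\ll X^n$, we have $|\mathcal B|\ll ZL^C$. Two applications of Cauchy's inequality and Lemma \ref{divisor} show that the sum in the lemma is at most
$$\sum_{\substack{\mathbf w\in\mathcal B\\ g(\mathbf w)\ne0}}r(g(\mathbf w))|S(\mathbf w)|^2
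\ll L^CZ^{1/2}\Big(\sum_{\mathbf w\in\mathcal B}|S(\mathbf w)|^2\Big)^{1/2}.$$
This proves the first assertion.

For the second, expand $|S|^2$ as a sum over $\iota$ and $\iota'$. The terms with $\iota=\iota'$ contribute $O(2^{-k}L^4|\mathcal B|)$ to the last sum. Let $\iota\ne\iota'$. Up to sign, the determinant formed by a row of $\Theta_\iota$ and a row of $\Theta_{\iota'}$ is one of
$$ab'-a'b\equiv bb'(\iota-\iota'),\qquad aa'+\delta bb'\equiv\iota bb'(\iota'-\iota)\pmod D,$$
and neither is zero. So the four rows are pairwise non-proportional. We apply Lemma \ref{neumann}, with $\phi$ the indicator function of $g(\mathbf w)\equiv m_0\pmod M$, and obtain
$$\sum_{\mathbf w\in\mathcal B}|S(\mathbf w)|^2\ll2^{-k}ZL^C+(DM)^CX^{2n}L^3\exp(-L^{c_0})\ll ZL^{-A}.\qedhere$$
\end{proof}

For $f\in\mathcal F$ and $\alpha\in\T$, put
$$T_f(\alpha)=\sum_{x\in\OO}f(x)e(\alpha x^2).$$
The following estimate is the main step towards Theorem \ref{thm2}. It is familiar that Cauchy's inequality over residue classes forces a divisor on the difference of two variables; see \cite[\S4.3]{DLLSZ} for a recent instance. Here we use all square roots of $1$ modulo $D$, and we treat all translates of $\alpha$ by $D$-torsion points at once.

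\begin{lemma}\label{small}
Let $f$ be uniform, and let $E\subseteq\T$ have measure $|E|\le\exp(-(\log L)^4)$. Then
$$\int_E|T_f(\alpha)|^4d\alpha\ll X^{2n}L^{-A}.$$
\end{lemma}

\begin{proof}
Let $\fp$ be odd, and let $c_z$ be complex numbers indexed by $z\in\OO/\fp$. Summing over the additive characters $\theta$ modulo $\fp$, we have
$$\sum_\theta\Big|\sum_zc_z\theta(z^2)\Big|^4=P\sum_h\Big|\sum_{y^2-z^2=h}c_y\overline{c_z}\Big|^2
\le P(P+3)\Big(\sum_z|c_z|^2\Big)^2.$$
Indeed, for $h\ne0$ the inner sum has $P-1$ terms and we use Cauchy's inequality, while for $h=0$ it is at most $2\sum|c_z|^2$ in modulus.

Fix a special $D$. The ring $\OO/D$ is a product of at most $nk$ fields, each with $P\ge L^2$. Its additive characters are $z\mapsto e(\gamma z)$, where $\gamma$ runs over the group $\Gamma=\{\gamma\in\T:D\gamma=0\}$ of order $D^n$. By Minkowski's inequality, the $\ell^2\to\ell^4$ norm of a tensor product of operators is at most the product of their norms. Since $(1+3L^{-2})^{nk}\ll1$, it follows that
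\begin{equation}\label{restr}
\sum_{\gamma\in\Gamma}\Big|\sum_{z\in\OO/D}c_ze(\gamma z^2)\Big|^4\ll D^{2n}\Big(\sum_{z\in\OO/D}|c_z|^2\Big)^2.
\end{equation}

Let $\iota$ run over the square roots of $1$ in $\Z/D$, and take
$$c_z(\alpha)=2^{-k}\sum_\iota\ \sum_{x\equiv\iota z\pmod D}f(x)e(\alpha x^2).$$
For each $\iota$, the map $z\mapsto\iota z$ permutes $\OO/D$ and preserves $z^2$. Therefore
$$T_f(\alpha+\gamma)=\sum_zc_z(\alpha)e(\gamma z^2)\qquad(\gamma\in\Gamma).$$
Moreover the $\iota$ form a group, so that
$$\sum_z|c_z(\alpha)|^2=\sum_mR(m)e(\alpha Dm),$$
where $R$ is given by \eqref{defR} with $\delta=-1$, $f_1=f$ and $f_2=\overline f$.

The set $E'=E+\Gamma$ is invariant under $\Gamma$ and has measure at most $D^n|E|$. By \eqref{restr} and Parseval's identity,
\begin{align*}
\int_E|T_f|^4&\le D^{-n}\int_{E'}\sum_{\gamma\in\Gamma}|T_f(\alpha+\gamma)|^4d\alpha\\
&\ll D^n\int_{E'}\Big|\sum_mR(m)e(\alpha Dm)\Big|^2d\alpha\\
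&\ll D^{2n}|E|\,|R(0)|^2+D^n\sum_{m\ne0}|R(m)|^2.
\end{align*}
The first term is $O(X^{2n}L^{-A})$, because $R(0)\ll X^nL^2$ and $D\le\exp(3(\log L)^3)$. The second is $O(X^{2n}L^{-A})$ by Lemma \ref{variance} with $M=1$.
\end{proof}

On the whole torus we need the correct power of $L$. For $K=\Q$ this goes back to Rieger \cite{R2}.

\begin{lemma}\label{fourth}
For $f\in\mathcal F$ we have $\int_\T|T_f(\alpha)|^4d\alpha\ll X^{2n}L^2$.
\end{lemma}

\begin{proof}
The integral is a weighted count of the solutions of $x_1^2-x_2^2=x_3^2-x_4^2$ with $|x_j|\le X$. By positivity and the triangle inequality in $L^4$, it is enough to treat the restrictions to $|x|\le X$ of $\Lambda$ and of the constant $L^{1/10}$. In both cases $\sum f(x)^2\ll X^nL$; for $\Lambda$ this follows from Mitsui's prime number theorem \cite{M1}. Hence the solutions with $x_1^2\in\{x_2^2,x_3^2,-x_4^2\}$ contribute $O(X^{2n}L^2)$.

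For any other solution there are $a,b,s,t\in K^\times$ with
$$\begin{pmatrix}x_1-x_2&x_3-x_4\\ x_3+x_4&x_1+x_2\end{pmatrix}
=\begin{pmatrix}as&at\\ bs&bt\end{pmatrix}.$$
Thus
\begin{equation}\label{forms}
2x_1=as+bt,\quad2x_2=bt-as,\quad2x_3=bs+at,\quad2x_4=bs-at,
\end{equation}
and $a^4\ne b^4$ because of the solutions already removed. Let $\mathrm h$ be the usual projective height relative to $K$. The product $\mathrm h(a:b)\mathrm h(s:t)$ is the height of the matrix, and so is at most $(2X)^n$. Changing the sign of $x_4$ transposes the matrix. We may therefore suppose that $h=\mathrm h(a:b)\le(2X)^{n/2}$.

For each point $(a:b)$, choose $a,b\in\OO$ so that the ideal $(a,b)$ belongs to a fixed finite set and $\max(|a_v|,|b_v|)\asymp h^{1/n}$ for all $v$. Then $s,t\in N_0^{-1}\OO$ for a fixed positive integer $N_0$, and
$$|s|,|t|\ll Y,\qquad\text{where } Y=Xh^{-1/n}\gg X^{1/2}.$$
There are $O(X^{2n}h^{-2})$ such pairs. Our choice of representatives also shows that $O(U^2)$ points have height at most $U$, so the sum of $h^{-2}$ over the points in question is $O(L)$. The number of solutions is thus $O(X^{2n}L)$, which settles the case of the constant function.

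For $\Lambda$, fix $(a:b)$ and put $z=X^c$ with $c$ small. If $\fp\nmid2N_0ab(a^4-b^4)$, then the product of the forms \eqref{forms} vanishes on exactly $4P-3$ of the $P^2$ classes $(s,t)$ modulo $\fp$. Each class modulo an ideal of norm at most $z^2$ contains its expected number of points of our box, up to an error $O(Y^{2n-1})$. Selberg's sieve with these primes $\fp$, restricted to $P\le z$, leaves $O(Y^{2n}L^{-4}(\log L)^4)$ pairs $(s,t)$. The pairs for which some $x_j$ is itself a prime of norm at most $z$ number $O(zL^nY^n)$, which is smaller. Multiplying by $L^4$ and summing over $(a:b)$ gives $O(X^{2n}L(\log L)^4)$.
\end{proof}

\begin{lemma}\label{units}
Let $\mathcal U$ be a finite set of units, let $0\ne\nu\in\OO$, and put
$$G(\alpha)=\sum_{u\in\mathcal U}e(\alpha\nu u^2).$$
Then $\|G\|_{L^{2q}(\T)}\ll q^n|\mathcal U|^{1/2}$ uniformly for integers $q\ge1$.
\end{lemma}

\begin{proof}
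Write $p=2q$. If $\Phi$ and $\Psi$ are trigonometric polynomials such that $\int|\Phi|^{p-2}\overline\Phi\Psi=0$, then
\begin{equation}\label{rio}
\|\Phi+\Psi\|_p^2\le\|\Phi\|_p^2+(p-1)\|\Psi\|_p^2;
\end{equation}
compare \cite{Rio}. To see this, note that the first derivative of $t\mapsto\|\Phi+t\Psi\|_p^2$ vanishes at $0$, and that its second derivative is at most $2(p-1)\|\Psi\|_p^2$ by H\"older's inequality.

Fix a place $v$, and let $G_j$ be the part of $G$ whose frequencies $m$ satisfy $p^j\le|m_v|<p^{j+1}$. If $\Phi$ is a sum of some $G_i$ with $i\le j-2$, then every frequency of $|\Phi|^{p-2}\overline\Phi$ has $|m_v|<p^j$. So \eqref{rio} applies with $\Psi=G_j$. Treating even and odd $j$ separately, we obtain by induction
$$\|G\|_p^2\le2p\sum_j\|G_j\|_p^2.$$
We repeat this at each of the other places. By the unit theorem, each of the resulting pieces contains $O((\log p)^n)$ terms. Estimating the pieces trivially gives $\|G\|_p^2\ll(p\log p)^n|\mathcal U|$.
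\end{proof}

\section{Proof of Theorem \ref{thm1}}

Let $\mathcal T$ be the compact set of $t\in K_\infty$ with $|t|\le1$ and $t_v\ge c_1$ at every real place, where $c_1>0$ is small in terms of $K$. By the unit theorem there is a unit $u$ with $\nu u^2/X^2\in\mathcal T$. In case (i) this holds for a suitable $X\asymp(\N\nu)^{1/(2n)}$. In case (ii) it holds for every large $X$, since we may prescribe the size of $u$ at all places except one complex place. Replacing $\nu$ by $\nu u^2$ preserves admissibility and multiplies the solutions of \eqref{eq} by $u$. It therefore suffices to show that, if $X$ is large and $\nu/X^2\in\mathcal T$, then \eqref{eq} has a solution with $\N\pi_j\asymp X^n$ for all $j$.

Every $t\in\mathcal T$ equals $F(\y)$ for some $\y$ with $0<|y_{j,v}|\le1/2$. Indeed, we may take $y_{j,v}=\sqrt{t_v}/2$ if $t_v\ne0$, and $\y_v=(1,i,1,i)/2$ if $t_v=0$. By compactness we can fix a weight $W\ge0$, supported in $(K_\infty^\times)^4$, with $\rho_W\gg1$ on $\mathcal T$.

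The integer $\N\nu\,\N\ff$ has $O(L)$ prime factors. So there are special numbers $D_1$ and $D_2$ coprime to it and to each other. Put $M=D_1D_2$. Let $\iota_1$ and $\iota_2$ run over the square roots of $-1$ in $\Z/D_1$ and $\Z/D_2$, and define
$$\mathcal N(f)=4^{-k}\sum_{\iota_1,\iota_2}\ \sum_{\substack{F(\x)=\nu\\ x_1\equiv\iota_1x_2\pmod{D_1}\\ x_3\equiv\iota_2x_4\pmod{D_2}}}
W(\x/X)\prod_{j=1}^4f(x_j).$$

Fix $\iota_1$ and $\iota_2$. Modulo a prime $\fp\mid D_1$ the conditions read $x_1\equiv\iota_1x_2$ and $x_3^2+x_4^2\equiv\nu$. Since $\fp\nmid\nu$, they have at least $(P-1)(P-5)$ solutions in units. The same holds for $\fp\mid D_2$. We apply Lemma \ref{model} to each of the resulting classes modulo $M$, and recall the remark after Lemma \ref{local}. This gives
\begin{equation}\label{lower}
\mathcal N(\Lambda^\sharp)\gg X^{2n}L^{-1}\prod_{\fp\mid M}\frac{P(P-5)}{(P-1)^3}\gg X^{2n}M^{-n}L^{-1}.
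\end{equation}

By Lemma \ref{split}, the difference $\mathcal N(\Lambda)-\mathcal N(\Lambda^\sharp)$ is an integral, against a measure of total variation $O(1)$, of sums
$$\sum_{D_1m_1+D_2m_2=\nu}R_1(m_1)R_2(m_2).$$
Here $R_1$ and $R_2$ are given by \eqref{defR} with $\delta=1$ and with $D=D_1$ and $D=D_2$ respectively, and one of the four functions involved is uniform. The equation confines $m_1$ to a reduced class modulo $D_2$, and $m_2$ to a reduced class modulo $D_1$. In particular both are nonzero. By Cauchy's inequality and Lemma \ref{variance},
$$\mathcal N(\Lambda)-\mathcal N(\Lambda^\sharp)\ll X^{2n}M^{-n}L^{-2}.$$
Together with \eqref{lower}, this shows that $\mathcal N(\Lambda)>0$. The support of $W$ ensures that the primes found have norms $\asymp X^n$, and Theorem \ref{thm1} follows.

\section{Proof of Theorem \ref{thm2}}

In this section implied constants may also depend on $\nu$. The positivity of $\mathfrak S(\nu)$ was noted after Lemma \ref{local}.

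We first evaluate $\mathfrak I(B)$. At a real place the quadric is a sphere, on which the local factor of $H$ is constant. At a complex place write $\y_v=\sqrt{\nu_v}(\mathbf a+i\mathbf b)$ with $\mathbf a,\mathbf b\in\R^4$. The equation becomes
$$\mathbf a\cdot\mathbf a-\mathbf b\cdot\mathbf b=1,\qquad\mathbf a\cdot\mathbf b=0,$$
and the local factor of $H$ is $|\nu_v|s$ with $s=\mathbf a\cdot\mathbf a+\mathbf b\cdot\mathbf b$. Polar coordinates in $\mathbf a$ and $\mathbf b$ show that $s$ has density proportional to $\sqrt{s^2-1}$ on $[1,\infty)$. Thus $\mathfrak I(B)$ is a positive constant times
$$\int_{\substack{s_1,\ldots,s_{r_2}\ge1\\ s_1\cdots s_{r_2}\le B/\sqrt{\N\nu}}}\ \prod_{i=1}^{r_2}\sqrt{s_i^2-1}\ ds_1\cdots ds_{r_2}.$$
Since $\sqrt{s^2-1}=s+O(1/s)$, we obtain
\begin{equation}\label{volume}
\mathfrak I(B)\sim c(K,\nu)B^2(\log B)^{r_2-1}.
\end{equation}

We claim that, for each fixed $\chi\in C_c^\infty(0,\infty)$,
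\begin{multline}\label{claim}
\sum_{F(\x)=\nu}\chi\Big(\frac{H(\x)}B\Big)\prod_{j=1}^4\Lambda(x_j)\\
=\kappa^{-4}\mathfrak S(\nu)\int\chi\Big(\frac{H}B\Big)d\mu_\infty+o\big(B^2(\log B)^{r_2-1}\big).
\end{multline}
This implies the theorem. Indeed, by \eqref{volume} we may approximate the indicator function of $(1/2,1]$ from above and below, and then sum over dyadic ranges. Each range of bounded height contains only finitely many solutions, since every local factor of $H$ is bounded below on the quadric.

The units act properly on $\mathcal Y=\prod_v(K_v^4\setminus\{\mathbf 0\})$ by scalar multiplication, and they preserve $H$. By the unit theorem, the set where $H\in\operatorname{supp}\chi$ is compact modulo this action. Choose a nonnegative $W_0\in C_c^\infty(\mathcal Y)$ with $\sum_uW_0(u\y)>0$ on that set, and put
$$W_1(\y)=\chi(H(\y))\,W_0(\y)\Big/\sum_uW_0(u\y).$$
If $\lambda$ is a large constant, then $W(\y)=W_1(\lambda\y)$ is a weight. With $X=\lambda B^{1/n}$, we have
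\begin{equation}\label{unfold}
\chi(H(\y)/B)=\sum_{u\in\OO^\times}W(u\y/X).
\end{equation}

Let $\mathcal U$ be the set of units with $\nu u^2/X^2\in F(\operatorname{supp}W)$. For $u\in\mathcal U$ we have $|\nu u^2|\le4X^2$. Moreover $\log|u_v|=L+O(1)$ at the real places, and $\log|u_v|=O(L)$ at the complex places. As these logarithms satisfy one linear relation,
\begin{equation}\label{sizeU}
|\mathcal U|\ll L^{r_2-1}.
\end{equation}
Define
$$\mathcal R(f)=\sum_{u\in\mathcal U}\ \sum_{F(\x)=\nu u^2}W(\x/X)\prod_{j=1}^4f(x_j).$$
Since $\Lambda(ux)=\Lambda(x)$, the identity \eqref{unfold} shows that the left hand side of \eqref{claim} equals $\mathcal R(\Lambda)$. The same identity and a change of variables give
$$\int\chi(H/B)\,d\mu_\infty=X^{2n}\sum_{u\in\mathcal U}\rho_W(\nu u^2/X^2).$$
Each $\nu u^2$ is admissible, and $\mathfrak S(\nu u^2)=\mathfrak S(\nu)$. By Lemma \ref{model} with $M=1$ and by \eqref{sizeU}, the right hand side of \eqref{claim} is therefore an asymptotic formula for $\mathcal R(\Lambda^\sharp)$. It remains to prove that
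\begin{equation}\label{goal}
\mathcal R(\Lambda)-\mathcal R(\Lambda^\sharp)=o(X^{2n}L^{r_2-1}).
\end{equation}

Let $G$ be as in Lemma \ref{units}. By Lemma \ref{split} and orthogonality, it is enough to bound
$$\int_\T|T_{f_1}T_{f_2}T_{f_3}T_{f_4}G|\,d\alpha,$$
where $f_1,\ldots,f_4\in\mathcal F$ and $f_1$ is uniform. Take $q=\lceil(\log L)^4\rceil$, and let
$$E=\{\alpha\in\T:\ |G(\alpha)|>2\|G\|_{L^{2q}(\T)}\}.$$
Then $|E|\le4^{-q}$, so Lemma \ref{small} applies to $E$. By H\"older's inequality, Lemmas \ref{small} and \ref{fourth}, and \eqref{sizeU}, the integral over $E$ is
$$\ll|\mathcal U|\,(X^{2n}L^{-10})^{1/4}(X^{2n}L^2)^{3/4}\ll X^{2n}L^{r_2-2}.$$
By Lemmas \ref{fourth} and \ref{units}, the integral over $\T\setminus E$ is
$$\ll q^n|\mathcal U|^{1/2}X^{2n}L^2\ll X^{2n}L^{(r_2+3)/2}(\log L)^{4n}.$$
For $r_2\ge6$ we have $(r_2+3)/2<r_2-1$. This proves \eqref{goal}, and with it Theorem \ref{thm2}.

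\end{document}
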